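\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\ov}{\overline}

\title{Primitive and satellite tuning for arbitrary polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_0$ be a polynomial with connected Julia set whose rational lamination $\lambda_0$ has a non-empty mapping schema $T$. We determine the image of the straightening map $\chi:\cR(\lambda_0)\to\cC(T)$. Nothing is assumed about the critical orbits of $f_0$, and $f_0$ need not be primitive. A map lies in the image if and only if it avoids a parabolic obstruction and a critical obstruction, both located where small Julia sets touch. In particular $\chi$ is onto for every primitive $\lambda_0$. It is a bijection if $\lambda_0$ is also finitely renormalizable.
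\end{abstract}

\maketitle

\section{Introduction}

Douady and Hubbard \cite{DH} invented straightening to explain the small copies of the Mandelbrot set. The inverse operation, tuning, inserts the filled Julia set of one polynomial into the Fatou components of another. A critically periodic quadratic polynomial can be tuned with every map of the Mandelbrot set, except with $z^2+1/4$ in the satellite case \cite{DH,Ha}.

In higher degree, Inou and Kiwi \cite{IK} attached to the rational lamination $\lambda_0$ of a polynomial $f_0$ a mapping schema $T$ and a straightening map $\chi:\cR(\lambda_0)\to\cC(T)$. For postcritically finite $f_0$ they proved that $\chi$ is injective and that its image, if not empty, contains all hyperbolic maps. Shen and Wang \cite{SW} proved that $\chi$ is onto when $f_0$ is hyperbolic and primitive. Wang \cite{W} proved that $\chi$ is a bijection when $f_0$ is primitive, has no neutral cycles, and has exactly two critical points, one periodic and the other a non-renormalizable point of the Julia set. It is remarked in \cite{W} that the proof of surjectivity extends to several non-renormalizable critical points. In the non-primitive, or satellite, case Inou and Wang \cite{IW} partially answered a question of Douady: a critically periodic unicritical polynomial can be tuned with any polynomial of the same degree that has connected Julia set and no parabolic fixed point.

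This leaves open the case of general critical orbits and the case of touching small Julia sets. We treat both at once. Precise definitions are in \S\ref{sec:lam}. Briefly, the small Julia sets correspond to the \emph{gaps} $L$ of $\lambda_0$, and a gap is \emph{marked} if it lies in the forward orbit of a critical gap. A marked gap has an internal angle $\alpha_L$. A \emph{contact class} is a class of $\lambda_0$ touching at least two gaps, and $\lambda_0$ is \emph{primitive} if there is none. Only finitely many contact classes are periodic. For $g\in\cC(T)$, let $\lambda_0\odot\lambda_g$ be the combinatorial tuning. We call $g$ \emph{admissible} if the following hold.
\begin{itemize}
\item[(a)] Whenever a periodic contact class $A$ touches a gap $L$, the ray of $g$ of angle $\alpha_L(A)$ in the fiber $L$ lands at a repelling point.
\item[(b)] No class of $\lambda_0\odot\lambda_g$ touches both a marked gap and a second gap with the same image.
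\end{itemize}

Our main result is the following.

\begin{ThmA}
Let $f_0$ be a polynomial with connected Julia set and non-empty mapping schema $T$, and fix an internal angle system. The image of $\chi:\cR(\lambda_0)\to\cC(T)$ is exactly the set of admissible maps. If $\lambda_0$ is primitive, then $\chi$ maps $\cC(\lambda_0)$ onto $\cC(T)$. If $\lambda_0$ is primitive and finitely renormalizable, then $\chi:\cC(\lambda_0)\to\cC(T)$ is a bijection.
\end{ThmA}

By \cite[Theorem~3.1]{W}, the last assertion contains the main theorem of \cite{W}. The necessity of (a) and (b) is easy, so most of the work goes into the converse.

\begin{ThmB}
Under the assumptions of Theorem~A, $f_0$ can be tuned with every admissible $g\in\cC(T)$.
\end{ThmB}

The proof is a direct quasiconformal (qc) surgery, without Thurston's algorithm. If one simply replaces the dynamics near the small Julia sets by $g$, orbits cross the non-conformal region arbitrarily often. To remove this distortion we use the fact that a Jordan domain with at most two marked boundary points has no conformal moduli. We choose the puzzle so that every returning orbit crosses such a domain, called a ribbon, and we re-embed the ribbons conformally. This replaces the distortion bound of Kahn \cite{Ka} used in \cite{SW,W}. Where small Julia sets touch, the re-embedding needs an inequality between moduli of sectors. We obtain it by changing the external class of $g$, an idea that comes from the intertwining surgery of Epstein and Yampolsky \cite{EY}.

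The surgery destroys the orbits of the free critical points. As in \cite{W}, we let them escape slowly and pass to a limit. Here the approximating maps are found by a fixed point argument inside one compact family, which prevents a parabolic degeneration in the limit. Injectivity is deduced from the rigidity of complex box mappings \cite{KS,CDKS}.

In the classical satellite setting the result takes a concrete form.

\begin{ThmC}
Suppose that no critical class of $\lambda_0$ touches a gap, as is the case when $f_0$ is hyperbolic. Then $f_0$ can be tuned with every $g\in\cC(T)$ for which the finitely many rays in \textup{(a)} land at repelling points outside the critical orbits of $g$. Moreover, for any postcritically finite $f_0$, the map $\chi$ is a bijection onto the set of admissible maps.
\end{ThmC}

Injectivity can fail for infinitely renormalizable $\lambda_0$; see Remark~\ref{rem:sharp}. We do not prove it for finitely renormalizable laminations that are neither primitive nor postcritically finite.

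In \S\ref{sec:lam} we collect the background and show that admissibility is necessary. The puzzle is built in \S\ref{sec:puzzle}, and the analytic tools are in \S\ref{sec:moduli}. Theorem~B is proved in \S\ref{sec:surgery}, and Theorems~A and~C in \S\ref{sec:bij}.

\section{Laminations and tuning}\label{sec:lam}

\subsection{Rational laminations}
Let $\cC_d$ be the set of monic centered polynomials of degree $d$ with connected Julia set. For $f\in\cC_d$, a point of the basin of infinity has B\"ottcher coordinates $(\theta,t)$, its \emph{angle} and its \emph{level}. The map acts by $(\theta,t)\mapsto(m\theta,dt)$, where $m$ is multiplication by $d$ on $\R/\Z$. The rays landing at a point $y$ cut the plane into the \emph{sectors} at $y$. The lamination $\lambda_f$ identifies rational angles whose rays land together. Its classes are finite and unlinked, and it is closed in $\Q/\Z\times\Q/\Z$ \cite{Ki}.

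Fix $f_0\in\cC_d$. We may assume that $\lambda_0=\lambda_{f_0}$ is non-trivial. The word \emph{class} refers to $\lambda_0$ unless another lamination is named. A class is \emph{critical} if $m$ is not injective on it. A \emph{side} of a class is a component of its complement in $\R/\Z$. The endpoints of a side, if distinct, form a \emph{leaf}.

Given a family $\cZ$ of classes, two irrational angles are \emph{$\cZ$-unlinked} if no iterated preimage of a member of $\cZ$ separates them. A \emph{gap} is the closure of an infinite unlinked class for the family of all classes. We call $\lambda_0$ \emph{finitely renormalizable} if, for some finite forward invariant $\cZ$, the closure of every infinite periodic $\cZ$-unlinked class is a gap. A class \emph{touches} the gaps that it meets, and it is \emph{buried} if it touches none. Put $\cC(\lambda_0)=\{f\in\cC_d:\lambda_f\supset\lambda_0\}$. We use the following facts from \cite{Ki} and \cite[\S3]{IK}.

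\begin{itemize}
\item[(L1)] The map $m$ sends each gap $L$ onto a gap, with a degree $\delta(L)$. Finitely many gaps are \emph{critical}, meaning $\delta(L)\ge2$. Every gap is eventually periodic, and every cycle of gaps contains a critical one. The endpoints of each complementary arc of a gap form a leaf. An internal angle system consists of monotone surjections $\alpha_L:L\to\R/\Z$, for marked $L$, which collapse these leaves and satisfy $\alpha_{mL}\circ m=\delta(L)\alpha_L$.
\item[(L2)] Each side is of one of two types, and $m$ preserves the type. Either its closure contains a gap through its endpoints (a \emph{gap side}), or leaves inside it converge to its pair of endpoints (a \emph{free side}).
\item[(L3)] Let $f\in\cC(\lambda_0)$. The rays at the ends of a complementary arc of a gap $L$ cut off an open \emph{limb} and land at its \emph{root}. Removing all limbs from $K(f)$ leaves a full continuum $K_L(f)$, on which the rational rays with angles in $L$ land. The map $f$ sends $K_L(f)$ onto $K_{mL}(f)$, homeomorphically if $\delta(L)=1$, and $f^{-1}K_L(f)=\bigcup_{mL'=L}K_{L'}(f)$.
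\end{itemize}

A complementary arc of a gap that is shorter than $1/d$ is mapped onto one that is $d$ times as long. Hence only finitely many periodic classes with at least two angles touch a gap.

Distinct sets $K_L(f)$ and $K_{L'}(f)$ have at most one common point, and they have one exactly when a class of $\lambda_f$ touches both gaps. That class contains every $\lambda_0$-class separating $L$ from $L'$. These are therefore finite in number, and by (L2) they form a \emph{chain}
\begin{equation}\label{eq:chain}
L=L_0,\ A_1,\ L_1,\ \dots,\ A_k,\ L_k=L'
\end{equation}
of gaps and contact classes in which consecutive terms touch.

\subsection{Renormalization and tuning}
The schema $T$ has the critical gaps as vertices, with degrees $\delta(L)$ and the first return map. We regard $g\in\cC(T)$ as a family of monic centered polynomials $g_L:\C_L\to\C_{mL}$ indexed by all marked gaps, with $g_L=\mathrm{id}$ if $\delta(L)=1$. Its filled Julia set $K(g)$ is connected in each fiber.

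A map $f\in\cC(\lambda_0)$ belongs to $\cR(\lambda_0)$ if its first return maps to the critical sets $K_L(f)$ extend to a polynomial-like map over $T$ with these filled Julia sets. Pulling back the domains then gives a polynomial-like restriction of $f$ itself over all marked gaps. It is hybrid equivalent to a unique $\chi(f)\in\cC(T)$ by a conjugacy that sends each rational ray of angle $\theta\in L$ to a curve with the access of the ray $\alpha_L(\theta)$. We say that $f$ is a \emph{tuning} of $f_0$ by $\chi(f)$. We also need combinatorial tuning and realization; see \cite[\S5 and Theorem~5.17]{IK}, \cite[Theorem~6.12]{In} and \cite{Ki}.

\begin{itemize}
\item[(L4)] For each $g\in\cC(T)$ there is a polynomial in $\cC(\lambda_0)$ without neutral cycles whose lamination $\lambda_0\odot\lambda_g$ has the following property. Rational angles $\theta,\theta'$ in a marked gap $L$ are equivalent if and only if the rays $\alpha_L(\theta),\alpha_L(\theta')$ of $g$ land together. If $f\in\cR(\lambda_0)$, then $\lambda_f=\lambda_0\odot\lambda_{\chi(f)}$.
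\end{itemize}

The stated property determines the lamination. Indeed, as in \eqref{eq:chain}, equivalent angles are joined by classes and by pairs lying in a common gap, and (L3) reduces every gap to a marked one.

A qc self-map of the exterior of a full continuum that fixes the ideal boundary moves points a hyperbolic distance bounded in terms of its dilatation. This gives the usual gluing principle \cite[Chapter~I]{DH}.

\begin{itemize}
\item[(G)] Let $\psi$ be qc near a full continuum $K$. Let $h$ be a qc map from the exterior of $K$ to that of $\psi(K)$, defined near $K$, with the same ideal boundary values as $\psi$. Then the map equal to $\psi$ on $K$ and to $h$ outside is qc, and it has the dilatation of $\psi$ a.e.\ on $K$.
\end{itemize}

\begin{Lemma}\label{lem:free}
Let $f\in\cC(\lambda_0)$, and let the rays of a periodic free side $s$ land at $y$. Let $B$ be the region between these rays and those of a leaf close to $s$, cut off at some level. Then no parabolic domain of $y$ lies on this side, and the pullbacks of $B$ along the cycle of $s$ shrink to $y$.
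\end{Lemma}

\begin{proof}
Let $f^r$ fix the rays of $s$. Since $\lambda_f$ has finite classes, a leaf close to $s$ does not land at $y$. The two arcs between $s$ and the leaf are short, so $f^r$ maps a smaller region $B'$ of the same kind univalently onto $B$. A parabolic domain of $y$ on this side would lie in $B'$. This is impossible, since it contains a critical point of $f^r$.

The iterates of the inverse branch $B\to B'$ converge to $y$ near the rays of $s$, hence locally uniformly. Suppose that a point other than $y$ lies in the closures of all pullbacks. Its $f^r$-orbit does not converge to $y$, so it returns infinitely often to a compact subset of $B$. Pulling this subset back gives a contradiction.
\end{proof}

In particular a buried periodic class lands at a repelling point that lies in no $K_L(f)$.

\begin{Lemma}\label{lem:crit}
A map $f\in\cC(\lambda_0)$ belongs to $\cR(\lambda_0)$ if and only if
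\begin{enumerate}
\item[(i)] every periodic contact class lands at a repelling point, and
\item[(ii)] for each marked $L$, the set $K_L(f)$ is a component of $f^{-1}K_{mL}(f)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $f\in\cR(\lambda_0)$. Then (ii) is clear. A periodic contact class lands at a point common to two periodic sets $K_L(f)$. If this point were parabolic, both sets would contain its attracting petals, which is absurd.

For the converse we use \cite[Theorem~B]{BOPT}. It says that a full invariant continuum $Y$ of a polynomial $P$ is the filled Julia set of a polynomial-like restriction, provided that $Y$ is a component of $P^{-1}(Y)$ and contains the immediate basins of all its attracting and parabolic periodic points. Take $Y=K_L(f)$ with $L$ of period $r$, and $P=f^r$. An attracting basin meets no closed ray, so it lies in $Y$. A parabolic domain of $y\in Y$ that is not in $Y$ lies in a limb with root $y$. By (i) the class of this limb is not a contact class, so the domain lies on a free side. This contradicts Lemma~\ref{lem:free}. The non-periodic marked gaps are handled by pulling back, using (ii).
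\end{proof}

By (L3) and (L4), condition (ii) is condition (b) for $\lambda_f$. A topological conjugacy preserves repelling points. Hence \emph{$\chi(f)$ is admissible for every $f\in\cR(\lambda_0)$.}

\section{Yoccoz puzzle}\label{sec:puzzle}

We need puzzle boundaries that avoid the points where $g$ may be parabolic. Let $\cE$ be the set of periodic classes that touch exactly one gap and lie in the orbit of a class with at least two angles. It is finite, since there are finitely many critical classes. A class is \emph{good} if its orbit avoids $\cE$. A good class with at least two angles is eventually mapped to a periodic class that is either buried or a contact class.

\begin{Lemma}\label{lem:good}
Assume that no class touches a marked gap and a second gap with the same image. Then every free side of a class in $\cE$ is a limit of leaves of good classes.
\end{Lemma}

\begin{proof}
For each such side $s$, fix a leaf $\ell_s$ as in Lemma~\ref{lem:free} so that the pair $R_s$ of open arcs between $s$ and $\ell_s$ misses $\cE$. The \emph{spine} of $s$ consists of the classes meeting both arcs. If it contains a good class, pulling back proves the claim for $s$. Otherwise we call $s$ bad.

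Let $s$ be bad. Start at a class of its spine and walk towards $s$. As long as the side facing $s$ is a gap side, cross that gap to the next class of the spine. Two consecutive gaps of the walk touch a class that is eventually mapped into $\cE$, so some iterate identifies them. By assumption, neither is marked while their images are distinct. Thus all gaps of the walk take the same number of steps to become marked. There are finitely many such gaps, so the walk stops at a class whose side facing $s$ is free.

That side is eventually mapped to a free side $s'$ of a class in $\cE$. So some iterate maps a pair of arcs, compactly contained in $R_s$ and bounded by leaves of the spine, homeomorphically onto $R_{s'}$. The spine of $s'$ pulls back into that of $s$, so $s'$ is bad too. Repeating the argument, we reach a bad side $s$ for which such a pair of arcs is mapped onto $R_s$ itself. The nested pullbacks converge to two periodic angles, and this pair is a limit of leaves. It therefore lies in a periodic class of the spine. This class is not in $\cE$, so it is good, a contradiction.
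\end{proof}

From here to the end of \S\ref{sec:surgery}, $g$ is admissible and $p$ is a polynomial without neutral cycles such that $\lambda_p=\lambda_0\odot\lambda_g$. By Lemma~\ref{lem:crit}, $p\in\cR(\lambda_0)$. Write $K_L=K_L(p)$, and let $K$ be the union of the marked $K_L$. Each bounded Fatou component of $p$ lies in some $K_L$, since infinitely many rays land on its boundary and no pair of rays cuts it.

A point of $K_L$ is a \emph{contact point} if it lies on a second set $K_{L'}$. By Lemma~\ref{lem:crit}(ii), a point $x$ of a marked $K_L$ is a root, or a contact point, if and only if $p(x)$ is. By \eqref{eq:chain}, periodic contact points are landing points of periodic contact classes. At a root that is not a contact point, each sector missing $K_L$ corresponds to a free side, which is eventually mapped to a side of a class in $\cE$.

\subsection{The pieces}
Choose a finite forward invariant set $X$ of roots of the marked gaps, containing all periodic ones. Consider the sectors missing $K_L$ at the non-contact points of $X$. In one sector of each cycle, choose the landing point of a good class close to the root. Pull it back so as to obtain one point in each of these sectors. These points and the contact points of $X$ are the \emph{vertices}; each is attached to a marked gap.

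The \emph{cone of slope $\kappa$} around $\theta$ is $\{(\theta',t):|\theta'-\theta|\le\kappa t\}$. Let $V^0_L$ be the set of points of level less than $t_0$ which, for each vertex $y$ of $L$, lie in a sector at $y$ that meets $K_L$. Remove from it the cones around the rays landing at these vertices, with slope $1$ at contact vertices and slope $1/2$ at the others. For small $t_0$ the result is a finite union of Jordan domains.

As $X$ grows, the chosen points approach the roots and $t_0\to0$, the closure of $V^0_L$ shrinks to $K_L$, by Lemma~\ref{lem:free}. So we may assume that it lies in the range of the polynomial-like restriction of $p$, and that these closures meet one another only at contact vertices. Let $V^n=\bigcup_L V^n_L$ be the $n$-th preimage of $V^0$ under this restriction. Its vertices are the preimages of those of $V^0$. Then $V^{n+1}\subset V^n$ and $\bigcap_n\ov{V^n}=K$. Put
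\[V=V^n,\qquad U=V^{n+1},\]
where $n$ will be taken large.

Let $y$ be a vertex of $U_L$ but not of $V_L$, and take a sector at $y$ that misses $K_L$. It contains at most one vertex $y_0$ of $V_L$, and $y_0$ is not a contact point. This is clear for $n=0$, where such a $y_0$ occurs once for each cycle of free sides, and it is preserved by pullback. The corresponding \emph{ribbon} $B$ is the part of the sector that lies on the $K_L$ side of $y_0$, below $3/4$ of the top level of $V$, and outside the cones of slope $3/4$ around the rays at $y$ and $y_0$. It is a Jordan domain with one or two vertices. We call $y_0$ its \emph{far vertex}. The ribbons are disjoint subsets of $V\setminus\ov U$, and $\ov B\setminus\{y_0\}\subset V$.

A \emph{landing domain} is a component of the set of points whose orbits meet $V$, at time $0$ or later. The complement of this set is denoted by $Z$. A \emph{return domain} is a component of the set of points of $V$ that return to $V$.

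\begin{Theorem}\label{thm:puzzle}
For all large $n$ the following hold.
\begin{enumerate}
\item The orbit of $\partial V$ misses $V$. So each landing domain is a Jordan domain, mapped properly onto a component of $V$ at its landing time, and a ray that enters it stays in it.
\item Each return domain outside $U$ lies in a ribbon and misses the cones of slope $1$ around the rays bounding that ribbon.
\item If an iterate of $p$ maps the sector of a ribbon at one of its vertices to a sector of $V$ at a vertex, then the latter vertex is a contact point.
\item Every critical orbit that meets $V$ meets every $V^k$.
\end{enumerate}
\end{Theorem}

\begin{proof}
The vertices of $V^1$ have finite orbits. These meet $K$ only at contact points, by the choice of good classes and the remark after Lemma~\ref{lem:free}. For large $n$, those contact points are vertices of $V$, the rest of these orbits misses $\ov V$, and $V$ misses the cones of slope $1$ around all rays landing on these orbits.

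For $1\le j\le n$, the sets $p^j(\partial V)\subset\partial V^{n-j}$ and $p^j(V\setminus U)\subset V^{n-j}\setminus V^{n-j+1}$ miss $V$. Now consider $\partial V$, and the parts of $V\setminus U$ in the cones named in (2). After $n$ steps they lie in the cones of the previous paragraph or at level at least $t_0$, and they remain there. This proves (1) and (3), and shows that return domains miss the cones. A return domain outside $U$ meets $K(p)$, and its top level is at most half that of $V$. So it lies in a ribbon, which proves (2). Finally, (4) holds for large $n$ because there are finitely many critical points.
\end{proof}

\section{Moduli of sectors and ribbons}\label{sec:moduli}

Let $N$ be a common multiple of the periods of the rays at the cycles on which the vertices land. If $y$ is a vertex and $p^k(y)$ is periodic, let $\rho_y$ be the repelling conformal germ at $y$ that fixes each ray landing there and satisfies $p^k\circ\rho_y=p^{k+N}$. The sectors of $V$, of $U$ and of the ribbons at $y$ are $\rho_y$-invariant near $y$. The \emph{modulus at $y$} of an invariant sector, for an invariant conformal structure, is the modulus of its quotient annulus. The same notions apply to $g$.

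\begin{Lemma}\label{lem:annuli}
Let $S_1\supset S_2\supset\cdots$ be homotopic essential annuli in a torus, all of modulus at least $\mu>0$. Then $\bigcap\ov{S_k}$ contains an annulus of modulus $\mu$ in the same homotopy class.
\end{Lemma}

\begin{proof}
Lift conformal embeddings of a fixed annulus of modulus $\mu$ into $S_k$. They become univalent maps of a strip that conjugate the unit translation to a fixed translation. After normalization they form a normal family, and any limit is univalent.
\end{proof}

\subsection{A model with room at the vertices}
Suppose that finitely many non-contact points of $K$ are given, each with a rational ray landing at it. We call these closed rays the \emph{legs}. They will be specified in \S\ref{sec:surgery}, independently of $n$.

\begin{Proposition}\label{prop:model}
There is a constant $C$ such that, for all large $n$, the following objects exist: qc maps $\Psi_L$ from a neighborhood of $\ov{V_L}$ to a neighborhood of $K(g)\cap\C_L$; qc maps $H_L$ between these neighborhoods with $K_L$ and $K(g)$ removed; and a conformal structure $\tau$ of bounded dilatation, standard on $K(g)$ and $g$-invariant on $\Psi(U)$. They have the following properties.
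\begin{enumerate}
\item $H\circ p=g\circ H$ on $\ov U\setminus K$, and $\Psi=H$ outside $U$. A rational ray of angle $\theta\in L$ is sent by $H$ to a curve with access $\alpha_L(\theta)$. Rational rays landing on $K_L$ are sent to landing curves, and two of these land together if and only if the rays do.
\item The structure $\sigma=\Psi^*\tau$ is $\rho_y$-invariant near $y$ in the sectors of $V$ at each contact vertex $y$, and these have modulus at most $C$. It is also invariant in each ribbon near each vertex, and there the modulus is at least $C+2$.
\item $\Psi$ maps the legs to arcs that are isotopic, relative to their landing points and to $\Psi(\partial U)$, to the closures of their $H$-images.
\end{enumerate}
\end{Proposition}

\begin{proof}
Compose the hybrid conjugacy from $p$ to $\chi(p)$ with the B\"ottcher conjugacy from $\chi(p)$ to $g$. This gives an exterior conjugacy $H_0$ from $p$ to $g$. An eventually invariant curve stays within bounded hyperbolic distance of a rational ray of $g$, and $\chi(p)$ has the same lamination as $g$. So $H_0$ has the ray properties in (1). By (a), each periodic contact point corresponds to a repelling point $x$ of $g$. Let $\mathfrak a$ be the finite set of angles of $g$ whose rays land at these points. Choose $C$ so that, in the quotient torus at each $x$, every annulus homotopic to the rays has standard modulus less than $C-1$.

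\emph{Step 1.} Fix a slope, and truncate the cones of $g$ around the angles in $\mathfrak a$ at a small level. These cones and their iterated preimages are then disjoint, or nested with a common tip. Indeed, any other overlap would iterate to an overlap with one of the finitely many first preimages. Do this for slope $1$. On the cones around $\mathfrak a$ put a structure $\tau$, invariant near the tips, that gives them very large moduli. Spread $\tau$ to the preimage cones, and let it be standard elsewhere. It is $g$-invariant near $K(g)$.

\emph{Step 2.} In the torus at $x$, the basin of infinity projects to finitely many annuli, one for each ray landing at $x$ \cite[\S18]{Mi1}. The cones of slope $\kappa$ exhaust these annuli as $\kappa\to\infty$. So the annuli complementary to the cones decrease to subsets of the projection of $K(g)$, on which $\tau$ is standard. By Lemma~\ref{lem:annuli}, we can fix $\kappa$ so that they have $\tau$-modulus at most $C$.

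\emph{Step 3.} Let $a\in\mathfrak a$. In the access $a$, the map $H_0$ sends two boundary curves of $V_L$ to invariant curves. Between them lie the images of finitely many sectors of $p$ that miss $K_L$; we remove from these the cones of slope $3/4$. In the quotient annulus of the access, all these boundary curves are disjoint essential quasicircles. Choose a compactly supported qc self-map of that annulus with two effects. It moves the two outer curves outside the cone of slope $\kappa$. It moves the inner sectors onto subsectors of the cone of slope $1$ of $\tau$-modulus at least $C+2$, which Step~1 allows.

Lift this map equivariantly along the cycle of $a$. It is supported in wide cones. Cut it off at a small level and lift it to all preimage cones, which are disjoint as in Step~1. We obtain a qc map $h$ of the exterior of $K(g)$ that commutes with $g$ near $K(g)$ and fixes the ideal boundary. Put $H=h\circ H_0$, and take $n$ so large that $\ov V$ lies where $H$ is a conjugacy and $H^*\tau$ is invariant. The required inequalities now hold at the periodic contact points, and hence by pullback at all contact vertices.

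\emph{Step 4.} Let $y_0$ be a far vertex. Change $H$ inside a small disc around $y_0$ so that, near $y_0$, the structure $H^*\tau$ is $\rho_{y_0}$-invariant and every sector, with the cones of slope $3/4$ removed, has modulus at least $C+2$. Lift the change to the iterated preimages of the disc. These are disjoint, and they do not affect the curves and sectors of Step~3. Every non-contact vertex of $U$ is an iterated preimage of a far vertex, so all ribbons now satisfy (2).

\emph{Step 5.} By the landing property in (1), $H$ maps the boundary of each component of $U$ to a Jordan curve, which is invariant near each vertex. Near a contact vertex, extend these boundary values equivariantly, by lifting a qc map between the quotient annuli. Then extend them quasiconformally to the whole component. The legs and their $H$-images are systems of disjoint arcs with the same outer endpoints, so the isotopy class of the extension can be chosen to satisfy (3). Let $\Psi$ be this extension on $U$, and $H$ elsewhere.
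\end{proof}

Define $F_*=\Psi^{-1}\circ g\circ\Psi$ on $U$, and $F_*=p$ elsewhere. This map is quasiregular, and $F_*:U\to V$ preserves $\sigma$. Put $K_*=\Psi^{-1}(K(g))$.

\subsection{Conformal re-embedding of ribbons}
Let $B$ be a ribbon. Let $S\subset B$ be a Jordan domain with the same vertices and invariant near them. Its boundary is piecewise smooth and meets $\partial B$ only at the vertices.

\begin{Lemma}\label{lem:ribbon}
Let $\sigma_v$ be conformal structures on $S$, depending continuously in measure on $v$ in a compact space, with uniformly bounded dilatation. Suppose that they are invariant in a fixed neighborhood of each vertex, with modulus at most $C+1$ there. Then there are uniformly qc homeomorphisms $u_v$ of $B$, continuous in $v$ and equal to the identity on $\partial B$, such that $u_v^*\sigma=\sigma_v$ on $S$.

Suppose that $B$ has a far vertex $y_0$, and let $E_0\subset\ov B\setminus\{y_0\}$ be compact. There is a compact set $E_1\subset\ov B\setminus\{y_0\}$, independent of $S$ and of the family, with the following property. For any compact $E\subset\ov S\setminus\{y_0\}$, the maps can be chosen so that $u_v(E_0\cup E)\subset E_1$.
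\end{Lemma}

\begin{proof}
At a vertex $y$, the quotient $(B/\rho_y,\sigma)$ is a straight cylinder of modulus at least $C+2$. The $\sigma_v$-modulus of $S/\rho_y$ is smaller and depends continuously on $v$. Choose a continuous family of uniformly qc maps $u'_v$ of $B$, equal to the identity on $\partial B$ and equivariant near the vertices, that carry $S/\rho_y$ onto the central subcylinder of that modulus. Let
\[u''_v:(S,\sigma_v)\to(S,(u'_v)^*\sigma)\]
be the conformal map fixing the vertices, normalized to fix three boundary points in all. It depends continuously on $v$.

The two quotient annuli at $y$ have equal moduli. So there are coordinates in which $\rho_y$ is the unit translation and $u''_v$ is a conformal map between two ends of the same strip. By reflection, it is a translation plus a term that tends to zero at the end.

Each component of $B\setminus\ov S$ is qc equivalent to $\R\times(0,1)$, with the germs $\rho_y$ acting as unit translations at the ends. On the side bounded by $S$, the map $u''_v$ induces a homeomorphism of $\R$. By the previous paragraph it moves points a bounded distance and is quasisymmetric on unit intervals, uniformly in $v$. Take the identity on the other side. After the exponential map, these boundary values form a uniformly quasisymmetric map of the line. Its Beurling--Ahlfors extension extends $u''_v$ to $B$, continuously in $v$. Put $u_v=u'_v\circ u''_v$.

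For the second part, identify $(B,\sigma)$ conformally with $\{|\operatorname{Im}w|<1\}$ so that $y_0=+\infty$, and let $E_0\subset\{\operatorname{Re}w<R\}$. By compactness of the family there are $\varepsilon>0$ and $R'>R$ such that, for all $v$,
\begin{itemize}
\item $u_v(S)\subset\{|\operatorname{Im}w|\le1-\varepsilon\}$ and $u_v(E_0\cup E)\subset\{\operatorname{Re}w<R'\}$;
\item the points of $u_v(E_0)$ with $|\operatorname{Im}w|>1-\varepsilon$ have $\operatorname{Re}w<R+1$.
\end{itemize}
Postcompose $u_v$ with $w\mapsto w-(R'-R)\eta(\operatorname{Im}w)$, where $\eta\ge0$ is piecewise linear, equals $1$ on $[-1+\varepsilon,1-\varepsilon]$ and vanishes at $\pm1$. This map is conformal on $u_v(S)$. So we may take $E_1$ to be the closure of $\{\operatorname{Re}w\le R+1\}$ in $\ov B$.
\end{proof}

\section{Quasiconformal surgery}\label{sec:surgery}

\subsection{A family of quasiregular maps}
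For large $n$, a critical point outside $V$ whose orbit meets $V$ is of one of two kinds. It is \emph{active} if its orbit meets every $V^k$ but never $K$. It is \emph{pinned} if its orbit reaches $K$, necessarily at a non-contact point. By (L3), a pinned point lies on two sets $K_L$, so rational rays land at it. At each point where a pinned orbit first reaches $K$ we choose one such ray. These are the legs of Proposition~\ref{prop:model}.

As $n\to\infty$, the landing times of the active points tend to infinity. Fix $n$ so large that the results above apply and the following hold:
\begin{itemize}
\item pinned orbits first meet $V$ when they reach $K$;
\item each active landing time exceeds $1$ and all pinned landing times;
\item active points in one landing domain of $V$ lie in one landing domain of every $V^k$.
\end{itemize}
A landing domain is called active or pinned if it contains a critical point of that kind.

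\begin{Lemma}\label{lem:angle}
For each active $D$ there is an irrational angle $\theta_D$ with the following property. For every class of $\lambda_p$, all critical values of $p|_D$ lie in the sector of that class which contains the ray $\theta_D$.
\end{Lemma}

\begin{proof}
Let $D^k$ be the landing domain of $V^k$ containing the critical points of $D$. Let $\theta_D$ lie in the closure of the set of angles of $p(D^k)$ for every $k$. It suffices to show that no rational $\theta$ has this property. If it did, then for every $k$ a one-sided neighborhood of $\theta$ would consist of angles of $p(D^k)$. The orbit of $\theta$ is finite, so at some fixed time the image of such a neighborhood would consist of angles of $V^k$, for infinitely many $k$. But the landing times of the $D^k$ tend to infinity.
\end{proof}

For each active $D$ take a closed Jordan disc $\Delta_D\subset p(D)$, to be specified in Lemma~\ref{lem:barrier}, and put $\Delta=\prod_D\Delta_D$. If there is no active domain, $\Delta$ is a point. Modify $p$ on a compact subset of $D$ to a piecewise smooth quasiregular cover of $p(D)$ with one critical point. Compose this with a smooth family of diffeomorphisms of $p(D)$, supported in a fixed compact set, that move the critical value to $v_D\in\Delta_D$. Making this change to $F_*$ on every active $D$ gives a family $F_{*,v}$, $v\in\Delta$. These maps have the same landing domains as $p$.

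Define a structure $\widehat\sigma_v$ as follows. It is $\sigma$ on $V$, its pullback under the landing map of $F_{*,v}$ on the other landing domains, and standard on $Z$. An orbit visits each active domain at most once before it lands in $V$. So the dilatation is uniformly bounded, and $\widehat\sigma_v$ is continuous in measure. On a ribbon $B$ put $\sigma_v=p^*\widehat\sigma_v$, and let $I$ be the closure of the union of the return domains in $B$.

\begin{Lemma}\label{lem:thin}
There is a domain $S$, containing $I$ apart from the vertices, such that Lemma~\ref{lem:ribbon} applies to the structures $\sigma_v$.
\end{Lemma}

\begin{proof}
The set $I$ consists of $K(p)\cap\ov B$ and lower parts of rays. We take for $S$ the region under the graph of a function of the angle that is slightly above $I$ and is invariant near the vertices. This is possible by Theorem~\ref{thm:puzzle}(2), once we know that $I$ is invariant near each vertex $y$. There are two cases.

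Suppose first that some iterate maps the sector of $B$ at $y$ to a sector of $V$. By Theorem~\ref{thm:puzzle}(3), the latter is at a contact vertex. Near $y$, the pair $(I,\sigma_v)$ is then a copy of this closed sector with the structure $\sigma$, and $\sigma_v$ is standard outside $I$. Thus $\sigma_v$ is invariant and independent of $v$ near $y$, and $I$ has modulus at most $C$ at $y$. By Lemma~\ref{lem:annuli}, $S$ can be chosen with modulus at most $C+1$.

Otherwise, points of $B$ near $y$ miss $V$ and the modified sets for as long as they follow the orbit of $p(y)$. So $I$ and $\sigma_v$ are again invariant in a fixed neighborhood of $y$. In the basin of infinity the return domains are locally finite and have disjoint closures. Hence the components of the interior of $I$ are the return domains. None of them has $y$ on its boundary, so $I/\rho_y$ contains no essential annulus. By Lemma~\ref{lem:annuli}, the standard modulus of $S$ at $y$ can be made arbitrarily small. The same is then true of its $\sigma_v$-modulus, uniformly in $v$.
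\end{proof}

Let $u_v$ be given by Lemma~\ref{lem:ribbon} on each ribbon and by the identity elsewhere. Define
\[F_v=F_{*,v}\circ u_v^{-1}.\]
This is a continuous family of quasiregular maps of degree $d$, equal to $p$ on $Z$.

The map $F_v$ preserves $\widehat\sigma_v$ outside $V$, on $U$, and on $u_v(J)$ for each return domain $J$ in a ribbon. It sends the rest of $V$ into $Z$, which is forward invariant and disjoint from $V$. So an orbit meets the set where $\widehat\sigma_v$ is not preserved at most once. Pulling back, we obtain an $F_v$-invariant structure of bounded dilatation that is standard near infinity and equals $\sigma$ on $K_*$. Therefore
\begin{equation}\label{eq:straight}
\Phi_v\circ F_v\circ\Phi_v^{-1}\ \text{is a monic centered polynomial}
\end{equation}
for a qc map $\Phi_v$ that is conformal near infinity and tangent to the identity there, and for which $\Phi_v\circ\Psi^{-1}$ is conformal a.e.\ on $K(g)$.

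\subsection{External rays of the family}
Pulling back from infinity defines levels and rays for $F_v$, and the level is continuous in the point and in $v$. A ray is \emph{unbroken} down to a given level if it meets no iterated preimage of a critical point down to and including that level. The only critical values of $F_v$ that can escape are the $v_D$. An $F_v$-ray coincides with the $p$-ray of the same angle until it enters a landing domain, and then it stays in that domain.

Let $\widehat u_v$ be $u_v$ on $V\setminus U$, and its lift under $p^j$ on $V^{n+j}\setminus V^{n+j+1}$. It is supported in the preimages of the ribbons. It is uniformly qc and fixes the ideal boundary of each $K_L$. Put $\xi_v=\Psi^{-1}\circ H\circ\widehat u_v$ on $V\setminus K$, and $\xi_v=\mathrm{id}$ outside $V$. Then
\begin{equation}\label{eq:xi}
F_v\circ\xi_v=\xi_v\circ p\qquad\text{on }V\setminus K.
\end{equation}
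This describes the $F_v$-rays in $V$.
\begin{itemize}
\item[(R1)] If a rational $p$-ray lands in $V$ at a point that reaches $K$ or $Z$ without returning to $V$ from outside, then the $F_v$-ray is its image under $\xi_v$.
\item[(R2)] Suppose that a $p$-ray enters a set $J_j\subset V^{n+j}$ which $p^j$ maps onto a return domain $J$ in a ribbon. Then the $F_v$-ray is $\xi_v(\gamma)$. Here $\gamma$ follows the $p$-ray as far as $\partial J_j$, and continues as the pullback of an $F_v$-ray under the homeomorphism $p^{j+1}:J_j\to p(J)$.
\end{itemize}

Call a class of $\lambda_p$ \emph{terminating} if the orbit of its landing point reaches $K\cup Z$.

\begin{Lemma}\label{lem:land}
Let $A$ be a terminating class of $\lambda_p$. Suppose that each $v_D$ lies on an unbroken $F_v$-ray of irrational angle $\theta'_D$. If the $\theta'_D$ are close enough to the $\theta_D$, depending only on $A$, then the $F_v$-rays with angles in $A$ land together.
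\end{Lemma}

\begin{proof}
All rational rays are unbroken, because the $\theta'_D$ are irrational. Let $z$ be the landing point of $A$ for $p$. We use induction on the time that $z$ takes to reach $K\cup Z$. We also show that the new landing point lies in the same landing domain as $z$, and that it lies in $K_*$ only if $z\in K$.

If $z\in Z$, the rays are unchanged. If $z\in K\cap V$, use (R1) and Proposition~\ref{prop:model}(1), recalling that $\widehat u_v$ moves points a bounded hyperbolic distance. If $z\in V\setminus K$, use (R1) or (R2) and the induction hypothesis.

Now let $z$ lie in a landing domain $D$ outside $V$. If $D$ contains no critical point, pull back by the homeomorphism $F_v|_D=p|_D$.

Let $D$ be active. The rays of $mA$ form a star in $p(D)$, both for $p$ and for $F_v$. For $p$, the critical values lie in the sector containing $\theta_D$. For $F_v$, the critical value lies in the sector containing $\theta'_D$, which has the same bounding angles. In both cases the complement of this sector lifts univalently. The two maps agree on $\partial D$, so the two stars have lifts with the same endpoints.

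Finally let $D$ be pinned. Its orbit meets no active domain before it lands, so $p$ and $F_v$ have the same landing map on $D$. The critical values of this map are landing points of legs. By Proposition~\ref{prop:model}(3) and (R1), the $F_v$-rays with the angles of the legs land at the same points and are isotopic to the legs. By induction, the image of $A$ gives a star in $V$ for both maps. Either both stars are disjoint from their respective legs, or both contain the same leg. The complement of the legs in a component of $V$ is a disc. So the stars are isotopic relative to the critical values, and their lifts join the same angles.
\end{proof}

\subsection{Placing the critical values}
We must first keep the critical values away from $\partial p(D)$, where the family degenerates.

\begin{Lemma}\label{lem:barrier}
The discs $\Delta_D$ and the maps $u_v$ can be chosen so that the following holds, for some levels $t_D>0$ and some open intervals $\Theta_D\ni\theta_D$. For all $v\in\Delta$ and $\theta\in\Theta_D$, the $F_v$-ray of angle $\theta$ is unbroken and independent of $v$ down to level $t_D$, and its points of level at most $t_D$ lie in the interior of $\Delta_D$.
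\end{Lemma}

\begin{proof}
Let $k$ be the landing time of $p(D)$. For $\theta$ in a small interval $\Theta_D$, the rays $m^k\theta$ enter a common set $J_j$ as in (R2), and the same is true at their next visit to $V$. We claim that the $F_v$-rays $\xi_v(\gamma)$ meet $V$ inside a set $W$, independent of $\Delta$ and $v$, whose closure meets $\partial V$ only where these rays enter $V$.

The map $\Psi^{-1}\circ H$ is fixed. The map $\widehat u_v$ preserves each of the finitely many preimages of ribbons that $\gamma$ meets, and it is the identity on the rest of $\gamma$. The closure of a ribbon $B$ meets $\partial V$ only at its far vertex $y_0$. So it suffices to keep the sets $u_v(p^i(\gamma)\cap B)$, $i\le j$, in a fixed compact subset of $\ov B\setminus\{y_0\}$.

The parts of $p^i(\gamma)\cap B$ that follow $p$-rays lie in a fixed compact set $E_0\not\ni y_0$. By Lemma~\ref{lem:ribbon}, it remains to confine the part in $J$ to a compact set $E\not\ni y_0$, which may depend on $\Delta$. This is clear unless $y_0\in\ov J$. In that case the return map of $J$ sends $y_0$ to a contact vertex of $V$. At this next visit to $V$, the ray again lies in the image under $\Psi^{-1}\circ H$ of finitely many preimages of ribbons and a compact set of arcs of $p$-rays. The closure of this fixed set contains no contact vertex of $V$. Pulling it back to $J$ gives $E$, and the claim follows.

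Now treat the active domains in order of increasing landing time. The landing map of $p(D)$ involves only domains already treated, and it equals $p^k$ near $\partial p(D)$. Choose $t_D$ slightly below the level at which the ray $\theta_D$ enters $p(D)$, and shrink $\Theta_D$. Down to level $t_D$, the orbits of the rays then miss the critical points, the ribbons and the sets where $F_{*,v}$ depends on $v$. Their lower parts lie in the pullback of a compact subset of $V$, by the claim. Choose $\Delta_D$ to contain this pullback in its interior, for all values of the earlier parameters. Finally, choose the maps $u_v$ as in the previous paragraph.
\end{proof}

\begin{Lemma}\label{lem:fixed}
Let $\theta'_D\in\Theta_D$ be irrational angles such that $m^j\theta'_D\ne\theta'_{D'}$ for all $j\ge1$ and all active $D,D'$. For each $r\in(0,1]$ there is $v\in\Delta$ such that every $v_D$ is the point of level $rt_D$ on the unbroken $F_v$-ray of angle $\theta'_D$.
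\end{Lemma}

\begin{proof}
Let $O\subset\Delta\times(0,1]$ be the open set of pairs $(v,r)$ for which each ray $\theta'_D$ is unbroken down to level $rt_D$. Let $\Gamma_r(v)$ be the tuple of the points at these levels. By Lemma~\ref{lem:barrier}, $\Gamma$ is a continuous map from $O$ into the interior of $\Delta$, and $\Gamma_1$ is constant and defined on all of $\Delta$. So $\Gamma_1$ has fixed point index $1$. By homotopy invariance of the index, it suffices to show that the set of fixed points with $r\ge r_0>0$ is compact in $O$.

Let $(v,r)$ be a limit of such fixed points. Then $v_D$ has level $rt_D$. We treat the domains in order of decreasing $t_D$. Suppose that the ray $\theta'_D$ breaks at or above level $rt_D$. Then for some $j\ge1$ the ray $m^j\theta'_D$ reaches a critical value $v_{D'}$ with $t_{D'}>t_D$. By induction, $v_{D'}$ lies on the unbroken ray $\theta'_{D'}$, and hence on no other ray. So $m^j\theta'_D=\theta'_{D'}$, which was excluded. Thus the ray $\theta'_D$ is unbroken, and by continuity $v_D$ is its point of level $rt_D$.
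\end{proof}

\subsection{Proof of Theorem B}
Apply Lemma~\ref{lem:fixed} with angles tending to the $\theta_D$ and with $r\to0$. Let $v^k\to v$ be a convergent sequence of the resulting parameters. No critical point of $F=F_v$ escapes, so the polynomial $f=\Phi_v\circ F\circ\Phi_v^{-1}$ of \eqref{eq:straight} belongs to $\cC_d$. The map $\Phi_v$ sends the rays of $F$ to the rays of $f$ with the same angles. We identify the two planes by $\Phi_v$.

\emph{Step 1: each terminating class lies in a class of $\lambda_f$.} Let $A$ be terminating, and let $m^jA$ land in $K\cup Z$. The closed $F_{v^k}$-rays of $m^jA$ converge uniformly to the closed $F$-rays. Indeed, they are either constant or given by (R1). In the second case they depend continuously on the parameter and stay within a uniformly bounded hyperbolic distance of a fixed landing curve. Since $F_{v^k}^j$ converges to the branched cover $F^j$, the lifts of these curves are equicontinuous. So the closed rays of $A$ converge uniformly as well. They land together for large $k$ by Lemma~\ref{lem:land}, and hence also in the limit.

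\emph{Step 2: $\lambda_f\supset\lambda_p$.} Let $A$ be a non-terminating class of $\lambda_p$, landing at $z$. The orbit of $z$ visits $V$ infinitely often. Pulling $V$ back along these visits gives nested domains $P_k\ni z$, bounded by rays of terminating classes.

The degrees of these pullbacks are bounded. Otherwise some critical point would lie in all the domains of the nest around a point of the cycle on which $z$ lands. Its orbit would meet $V$. But the cycle misses some $V^j$, and so do the deep domains of its nests. This contradicts Theorem~\ref{thm:puzzle}(4).

Thus the angles of $P_k$ form a bounded number of arcs, whose lengths tend to zero. They converge to a finite, eventually invariant set $A'\supset A$ of rational angles. Consecutive arcs are joined by pairs in $\lambda_f$, by Step~1. Since $\lambda_f$ is closed, $A'$ lies in one class of $\lambda_f$. In particular $f\in\cC(\lambda_0)$.

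\emph{Step 3: $f\in\cR(\lambda_0)$.} Let $L$ be marked, and let $K_{*,L}$ be the corresponding part of $K_*$. The rational rays with angles in $L$ land on a dense subset of $\partial K_{*,L}$. So $K_{*,L}\subset K_L(f)$. Conversely, $K(f)\setminus\ov{V_L}$ is contained in the limbs of $L$. Hence the orbit of $K_L(f)$ stays in the closures of the sets $V_{m^jL}$, and therefore in those of the sets $U_{m^jL}$. The non-escaping set of $F$ on $\ov U$ is $K_*$, so $K_L(f)=K_{*,L}$.

The set $F^{-1}(\ov{V_{mL}})$ equals $p^{-1}(\ov{V_{mL}})$, and $\ov{U_L}$ is one of its components. This gives Lemma~\ref{lem:crit}(ii). Near a periodic contact point, $F$ is conjugate to $g$ on the sectors of $V$ and equals $p$ elsewhere. Both are repelling there, so the point is topologically repelling, and hence repelling. By Lemma~\ref{lem:crit}, $f\in\cR(\lambda_0)$.

\emph{Step 4: $\chi(f)=g$.} The qc map $\Psi_L\circ\Phi_v^{-1}$ is defined near $K_L(f)$. On this set it conjugates $f$ to $g$ and is conformal almost everywhere. It sends each rational ray of angle $\theta\in L$ to a curve with access $\alpha_L(\theta)$. Now compose the hybrid conjugacy from $f$ to $\chi(f)$ with the B\"ottcher conjugacy from $\chi(f)$ to $g$. This is an exterior conjugacy with the same effect on these accesses, and so with the same ideal boundary values. By (G), the two maps glue to a hybrid conjugacy from $f$ to $g$ that respects the markings. \qed

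\section{Bijectivity of the straightening map}\label{sec:bij}

\begin{Theorem}\label{thm:inj}
If $\lambda_0$ is primitive and finitely renormalizable, then $\chi$ is injective.
\end{Theorem}

We use the rigidity theorem for complex box mappings $R:\cU\to\cW$, due to Kozlovski and van Strien \cite{KS}, in the form given in \cite[Theorem~6.1]{CDKS}. Let $K(R)$ be the non-escaping set. The map is \emph{dynamically natural} if three conditions hold. Each component of $\cU$ has an iterate not contained in $\cU$. The points of $K(R)$ whose orbits avoid some puzzle neighborhood of the critical set form a null set. Each orbit in $K(R)$ passes infinitely often through components of $\cU$ that are surrounded in $\cW$ by annuli of modulus bounded below.

For non-renormalizable, dynamically natural maps the theorem asserts the following. Puzzle pieces shrink to points. If $K(R)$ is nowhere dense, it carries no invariant line field. Finally, suppose that a qc map $\cW\to\widetilde\cW$ sends $\cU$ to $\widetilde\cU$, conjugates on $\partial\cU$, and makes two such maps combinatorially equivalent. Then it agrees on $\cW\setminus\cU$ with a qc conjugacy.

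Let $f,\widetilde f\in\cR(\lambda_0)$ have the same straightening. By (L4) they have the same lamination. Let $\beta$ be the B\"ottcher conjugacy between them, and $\psi$ the hybrid conjugacy that respects the markings. From now on, $K$ is the union of the marked sets $K_L(f)$.

Take a family $\cZ$ as in the definition of finite renormalizability. A class with at least two angles that is not good has exactly one gap side. By Lemma~\ref{lem:good}, its other sides are limits of iterated preimages of finitely many good leaves. So we may assume that $\cZ$ consists of buried classes. Their rays and an equipotential define Yoccoz puzzles for $f$ and $\widetilde f$, which $\beta$ identifies at every depth. All vertices are eventually repelling.

A periodic nest of pieces that contains a critical point has infinitely many angles, so it shrinks to a marked $K_L(f)$. A periodic nest whose cycle contains no critical point shrinks to a point \cite{Mi2}. Hence all bounded Fatou components eventually fall into $K$. Also, every piece containing a given point compactly contains a deeper piece around that point, unless the point is a vertex.

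Let $Q$ be the set of critical points that are neither vertices nor in $K$. Their nests are not periodic. Their orbits miss $K$, by primitivity and (L3).

\begin{Lemma}\label{lem:nice}
There is a finite union $\Omega$ of arbitrarily deep pieces, met by the orbit of every point of $Q$, such that $\bigcup_{k\ge1}f^k(\partial\Omega)$ is at positive distance from $\ov\Omega$.
\end{Lemma}

\begin{proof}
Say that $c$ accumulates on $c'$ if the orbit of $f(c)$ meets every piece containing $c'$. This relation is transitive. So we can choose points $c_i\in Q$ in distinct nests, none accumulating on another, such that the orbit of each point of $Q$ meets every piece around some $c_i$.

Choose $N$ so large that the pieces $P_i\ni c_i$ of depth $N$ have disjoint closures, which miss $K$, the periodic vertices and the critical orbits consisting of vertices. Require also that the orbit of $f(c_i)$ meets $P_j$ only if $j=i$ and $c_i$ accumulates on itself. Let $\Omega_i\Subset P_i$ be a deep piece containing $c_i$. If $c_i$ accumulates on itself, take $\Omega_i$ to be a pullback of $P_i$.

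A forward image of $\partial\Omega_i$ either misses all open pieces of depth $N$, or lies in the closure of a piece of depth at least $N$ that meets the orbit of $c_i$. So it can meet $\ov{\Omega_j}$ only if $j=i$ and $c_i$ accumulates on itself. In that case we use an argument of Levin from \cite[\S2.2]{KS}. If $f^l$ sends a vertex of $\Omega_i$ to a vertex of $\Omega_i$, then it sends a vertex of $P_i$ to a vertex of $P_i$. As these are not periodic, $l\le l_0$ for some $l_0$ depending only on $P_i$. But the nest of $c_i$ is not periodic, so for deep $\Omega_i$ the sets $\ov{\Omega_i}$ and $f^l(\ov{\Omega_i})$ are disjoint when $1\le l\le l_0$.
\end{proof}

Let $\cW$ be the union of $\Omega$ and the components of its first entry domain that meet $Q$. We take $\Omega$ so deep that the critical points in each component of $\cW$ belong to one nest. Let $R:\cU\to\cW$ be the first return map.

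Choose a slightly larger neighborhood $\Omega'$ of $\ov\Omega$. It can be chosen to miss the forward images of $\partial\Omega$, and so that no critical orbit meets $\Omega'\setminus\Omega$ before its first entry into $\Omega$. The pullback of $\Omega'$ along a first return to $\Omega$ then lies in $\Omega$ and has bounded degree. So $R$ is a non-renormalizable complex box mapping, and the components of $\cU$ in $\Omega$ are surrounded by annuli of modulus bounded below.

\begin{Lemma}\label{lem:porous}
Let $x\in K(f)$ have an orbit that contains no vertex and misses $K$. Suppose that it avoids a puzzle neighborhood of each point of $Q$ that returns to $\cW$. Then the pieces around $x$ shrink to $x$, and $x$ is not a density point of $K(f)$.
\end{Lemma}

\begin{proof}
Let $N$ exceed the depths of these neighborhoods, of $\cW$ and of the critical vertices. The orbit of $x$ leaves a fixed neighborhood of $K$ and of the vertices of depth $N$ infinitely often. So it accumulates at a point $w$ outside these sets. The closed pieces of large depth containing $w$ form a neighborhood $W$ of $w$. It is compactly contained in a Jordan domain $W'$ that lies in a piece of depth $N$ and misses $K$.

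Pull $W'$ back along the orbit of $x$. The only critical points that can be met are points of $Q$ that never return to $\cW$, and they can be met only at the last visit to $\cW$. So the degree is at most $d$. Since $x\in J(f)$, the pullbacks of $W$ shrink to $x$. The set $W$ contains a disc in the basin of infinity, so the Koebe distortion theorem for maps of bounded degree finishes the proof.
\end{proof}

It follows that $R$ is dynamically natural. The same holds for the corresponding map $\widetilde R$.

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Fix a depth $N$ larger than that of $\cW$, so large that the unions $V\supset U$ of the pieces of depths $N-1$ and $N$ meeting $K$ lie in the polynomial-like domain. By \cite[Lemma~5.3]{KSS}, there is a qc map $H_0$ that equals $\beta$ outside the pieces of depth $N$. Redefine it on $U\setminus K$ by successively lifting $H_0|_{V\setminus U}$. The new map equals $\beta$ on all preimages of $\partial V$ in $U$, so it has the same ideal boundary values as $\psi$. By (G), it extends by $\psi$ on $K$.

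Define $H_{k+1}$ to be $H_0$ on $\cW$ and the lift of $H_k$ elsewhere. On a piece of depth $N$ outside $\cW\cup U$ the lift is univalent. On $U$ we lift outside $K$ and glue with $\psi$ as before. The maps $H_k$ are uniformly qc and stabilize at every escaping point. Their limit $H$ is a conjugacy outside $\cW$. It equals $\psi$ on $K$, and it equals $\beta$ at the escaping points that never enter $\cW$.

Let $W$ be a component of $\cW$. The critical values of $f|_W$ lie in one nest. Either they lie in one component of the landing domain of $\cW$, or they never enter $\cW$. In the second case Lemma~\ref{lem:porous} shows that there is just one critical value, and that $H$ sends it to the critical value of $\widetilde f$. In both cases $H$ lifts to $W$ outside at most one component of $\cU$, with boundary values $\beta$. Extend the lift quasiconformally to that component.

The resulting map $\cW\to\widetilde\cW$ sends $\cU$ to $\widetilde\cU$ and conjugates on $\partial\cU$. It makes $R$ and $\widetilde R$ combinatorially equivalent, since $\beta$ identifies the puzzles at all depths. So it agrees on $\cW\setminus\cU$ with a qc conjugacy between $R$ and $\widetilde R$. Pull this conjugacy back univalently to the landing domain of $\cW$, and use $H$ elsewhere. We obtain a qc conjugacy between $f$ and $\widetilde f$.

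Its dilatation vanishes on the basin of infinity and almost everywhere on the preimages of $K$. It vanishes almost everywhere on $K(R)\subset J(f)$ and its preimages, because there is no invariant line field. The rest of $K(f)$ is a null set, by Lemma~\ref{lem:porous}. So the conjugacy is affine. It is tangent to the identity at infinity and both maps are centered, so $f=\widetilde f$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The image of $\chi$ is the set of admissible maps, by Theorem~B and the remark after Lemma~\ref{lem:crit}. If $\lambda_0$ is primitive, then (a) is vacuous and (b) follows from \eqref{eq:chain}. For the same reasons, Lemma~\ref{lem:crit} gives $\cC(\lambda_0)=\cR(\lambda_0)$. The last assertion is Theorem~\ref{thm:inj}.
\end{proof}

\begin{proof}[Proof of Theorem C]
We have to check (b). If it fails, there is a chain \eqref{eq:chain} with $mL_0=mL_k$. The incidence graph of gaps and classes has no cycles, so the image of the chain folds at some term. A fold at $A_i$ would make $A_i$ a critical class touching a gap. So there is a fold at some $L_i$ with $0<i<k$. Then $\alpha_{L_i}(A_i)$ and $\alpha_{L_i}(A_{i+1})$ are distinct angles with the same image, whose rays land together. Their landing point is a critical point of $g$. All images of $A_i$ are contact classes, because no critical class touches a gap. So this critical point is eventually mapped to the landing point of a ray in (a), contrary to the assumption. The last assertion follows from Theorem~A and \cite[Theorem~B]{IK}.
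\end{proof}

\begin{Remark}\label{rem:sharp}
Some restriction on renormalization is needed for injectivity. Henriksen \cite{He} found distinct cubic polynomials $h_1,h_2$ with the same lamination and with all cycles repelling. Take a primitive hyperbolic quartic polynomial with two superattracting cycles, of local degrees $2$ and $3$, and tune it with $(z^2,h_1)$ and with $(z^2,h_2)$. The two tunings are distinct and have a common lamination $\lambda_1$. Its gaps are those lying over the quadratic vertex, so $\lambda_1$ is primitive. The straightening map of $\lambda_1$ sends both tunings to $z^2$.
\end{Remark}

\begin{thebibliography}{BOPT}

\bibitem[BOPT]{BOPT} A.~Blokh, L.~Oversteegen, R.~Ptacek and V.~Timorin, \emph{Quadratic-like dynamics of cubic polynomials}, Comm. Math. Phys. 341 (2016); arXiv:1305.5799.

\bibitem[CDKS]{CDKS} T.~Clark, K.~Drach, O.~Kozlovski and S.~van Strien, \emph{The dynamics of complex box mappings}, Arnold Math. J. 8 (2022); arXiv:2105.08654.

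\bibitem[DH]{DH} A.~Douady and J.~H.~Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).

\bibitem[EY]{EY} A.~Epstein and M.~Yampolsky, \emph{Geography of the cubic connectedness locus: intertwining surgery}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).

\bibitem[Ha]{Ha} P.~Ha\"{\i}ssinsky, \emph{Modulation dans l'ensemble de Mandelbrot}, in The Mandelbrot set, theme and variations, Cambridge Univ. Press, 2000.

\bibitem[He]{He} C.~Henriksen, \emph{The combinatorial rigidity conjecture is false for cubic polynomials}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem[In]{In} H.~Inou, \emph{Combinatorics and topology of straightening maps II: discontinuity}, arXiv:0903.4289.

\bibitem[IK]{IK} H.~Inou and J.~Kiwi, \emph{Combinatorics and topology of straightening maps I: compactness and bijectivity}, Adv. Math. 231 (2012); arXiv:0809.1262.

\bibitem[IW]{IW} H.~Inou and Y.~Wang, \emph{Satellite tuning via intertwining surgery}, preprint.

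\bibitem[Ka]{Ka} J.~Kahn, \emph{Holomorphic removability of Julia sets}, Stony Brook IMS preprint, 1998.

\bibitem[Ki]{Ki} J.~Kiwi, \emph{Rational laminations of complex polynomials}, Contemp. Math. 269 (2001).

\bibitem[KSS]{KSS} O.~Kozlovski, W.~Shen and S.~van Strien, \emph{Rigidity for real polynomials}, Ann. of Math. 165 (2007).

\bibitem[KS]{KS} O.~Kozlovski and S.~van Strien, \emph{Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials}, Proc. London Math. Soc. 99 (2009); arXiv:math/0609710.

\bibitem[Mi1]{Mi1} J.~Milnor, \emph{Dynamics in one complex variable}, third edition, Princeton Univ. Press, 2006.

\bibitem[Mi2]{Mi2} J.~Milnor, \emph{Local connectivity of Julia sets: expository lectures}, in The Mandelbrot set, theme and variations, Cambridge Univ. Press, 2000.

\bibitem[SW]{SW} W.~Shen and Y.~Wang, \emph{Primitive tuning via quasiconformal surgery}, arXiv:2010.05199.

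\bibitem[W]{W} Y.~Wang, \emph{Primitive tuning for non-hyperbolic polynomials}, arXiv:2103.00732.

\end{thebibliography}

\end{document}
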